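\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\res}{res}

\title{Formality thresholds for configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

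\begin{abstract}
We determine when the cochain algebra of the space of $r$ ordered points in $\R^d$, $d\geq2$, is formal over the integers or a field of positive characteristic. Over $\Z$ and in characteristic $2$ this happens if and only if $r\leq 2\lfloor d/2\rfloor+1$. In odd characteristic $p$ it happens if and only if $r\leq (d-2)(p-1)+3$. The same classification holds for the surjection and Barratt--Eccles models.
\end{abstract}

\maketitle

\section{Introduction}

A differential graded algebra is \emph{formal} if a zig-zag of quasi-isomorphisms of associative algebras connects it to its cohomology.
In characteristic zero the cochains of the ordered configuration space $\Conf_r(\R^d)$ are formal \cite{Kon,LV}.
To study other coefficients, Medina-Mardones, Pizzi and Salvatore \cite{MPS} constructed an $E_\infty$-structure on multisimplicial chains, together with zig-zags of $E_\infty$-coalgebras joining the surjection complex $\mathcal X_d(r)$, the Barratt--Eccles complex $\mathcal E_d(r)$ and the singular chains of $\Conf_r(\R^d)$.
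The application they propose is to extend the non-formality of planar configuration spaces \cite{Sal} to higher dimensions.

Our objective is to decide in all cases whether the dual zig-zags of algebras can be continued to the cohomology ring.
Fix $d\geq2$.
We prove in Theorem~\ref{t:main} that, over a field of characteristic $p$, the cochains of $\Conf_r(\R^d)$ are formal if and only if
\[
r\ \leq\ r_p(d)\coloneqq
\begin{cases}
2\lfloor d/2\rfloor+1 & p=2,\\
(d-2)(p-1)+3 & p\text{ odd},
\end{cases}
\]
and that over $\Z$ they are formal if and only if $r\leq r_2(d)$.
For $r>r_p(d)$ the first higher product that cannot be removed has arity exactly $(p-1)(d-1)+2$.

Let us compare this with earlier work.
Salvatore \cite{Sal} proved formality over any ring for $r\leq d$ and for $(r,d)=(3,2)$, and non-formality over $\F_2$ for $d=2$ and $r\geq4$.
To our knowledge, no non-formal example was known with $d\geq3$ or $p$ odd.
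Cirici and Horel \cite{CH} obtained partial formality for $d$ even from Galois actions.
Boavida de Brito and Horel \cite{BH} constructed such actions in every dimension and deduced formality for $r\leq p-1$.
The vanishing of the higher products below our critical arity can be derived from their action by the method of Drummond-Cole and Horel \cite{DH}, and by a degree count it gives formality for $r\leq(d-2)(p-1)+2$.
Our contribution is the treatment of all larger values of $r$.

Non-formality is proven without computing the obstruction class.
In Section~\ref{s:forget} we show that the deformations of the cohomology ring are controlled, in a range, by those of the subring coming from $r$ of the points.
This is an analogue in higher cohomological degrees of Ihara's injectivity theorem for derivations of braid Lie algebras \cite{Iha}.
It implies that formality for $r$ points forces $\Z/p$-equivariant formality, up to the critical arity, for $r+p$ points.
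We see in \S\ref{ss:free} that this is incompatible with the freeness of the action.
The use of freeness to obstruct \emph{equivariant} formality comes from \cite{CH}.
One further case, in characteristic $2$, is treated in \S\ref{ss:two}.

In Section~\ref{s:formal} we prove formality up to the threshold.
The integral statement and all non-formality statements use only elementary homological algebra and topology.
Formality at odd primes also uses a Galois action and the multisimplicial cup product on the cubes of a Boardman--Vogt resolution.

\section{Obstruction theory}

The coefficient ring $\kk$ is a field, except that $\kk=\Z$ is also allowed in this section and in \S\ref{ss:even}.
Brackets are graded commutators, and we write $\pm$ for signs that play no role.

\subsection{Cohomology and its Koszul dual}

We refer to \cite{CG} and \cite[\S\S2--3]{Sal} for the following facts.
For a finite set $S$ let $A_S$ be the singular cochain algebra of $\Conf_S(\R^d)$ and $H_S$ its cohomology.
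We write $A_r$ and $H_r$ if $S=\{1,\dots,r\}$.
The graded commutative algebra $H_S$ has generators $x_{ij}=(-1)^dx_{ji}$ of degree $d-1$ and relations
\[
x_{ij}^2=0,\qquad x_{ij}x_{jl}+x_{jl}x_{li}+x_{li}x_{ij}=0.
\]
We give the generators \emph{weight} one.
The module $H_S$ is free, with Poincar\'e polynomial $\prod_{j=1}^{|S|-1}(1+jz)$ for the weight.

The algebra $H_S$ is Koszul.
Its dual $U_S$ is the Hopf algebra with primitive generators $t_{ij}=(-1)^dt_{ji}$, of weight one and homological degree $d-2$, and relations
\[
[t_{ij},t_{ln}]=0,\qquad [t_{ij},t_{il}+t_{jl}]=0
\]
for distinct indices.
For $a\in S$, the elements $t_{al}$ freely generate a subalgebra $T_a$, whose augmentation ideal $T_a^+$ is stable under brackets with all generators.
Multiplication $T_a\ot U_{S-a}\to U_S$ is bijective, and the projection $\pi_a\colon U_S\to U_{S-a}$ has kernel $T_a^+U_{S-a}$.

\subsection{Minimal models}\label{ss:minimal}

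A \emph{minimal model} of $A_S$ is an $A_\infty$-structure $(m_2,m_3,\dots)$ on $H_S$ with an $A_\infty$-quasi-isomorphism to $A_S$ inducing the identity.
Minimal models exist, and $A_S$ is formal if and only if it has one with $m_n=0$ for all $n\geq3$; requiring strict units makes no difference \cite{Kad,Lef}.
We say that $A_S$ is \emph{$A_n$-formal} if it has one with $m_3=\dots=m_n=0$.

A minimal model can be transported along any sequence $(\id,\varphi_2,\varphi_3,\dots)$ of multilinear maps with $|\varphi_n|=1-n$.
If $m_3=\dots=m_{n-1}=0$, then $m_n$ is a Hochschild cocycle.
Transport along $\id+\varphi_{n-1}$ changes it by $\pm\delta\varphi_{n-1}$ and fixes the lower operations.
An infinite sequence of such changes of increasing arity converges.

If a cochain of arity $n$ lowers the weight by $e$, we call $e$ its \emph{drop} and $n-e$ its \emph{level}.
Since $|m_n|=2-n$, a nonzero operation $m_n$ has
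\begin{equation}\label{e:level}
\text{drop } e,\qquad \text{arity } n=e(d-1)+2,\qquad \text{level } e(d-2)+2
\end{equation}
for some $e\geq0$.
In characteristic $p$ we set
\[
K=(p-1)(d-1)+2,
\]
the arity corresponding to $e=p-1$.

\subsection{Hochschild cohomology}

For a $U_S$-module $M$ put $\rH^q(S;M)=\Ext^q_{U_S}(\kk,M)$.
These groups are computed by the Koszul complex $H_S\ot M$, with differential $\sum_{i<j}x_{ij}\ot t_{ij}$ and with $q$ the weight in $H_S$.

Let $S_0\subseteq S$.
The Koszul bimodule resolution of $H_{S_0}$ identifies the Hochschild complex $C^*(H_{S_0},H_S)$, up to quasi-isomorphism, with $H_S\ot U_{S_0}$.
Here arity is the weight in $U_{S_0}$, and the differential is the bracket with $\sum x_{ij}\ot t_{ij}$.
Since $H_S$ is graded commutative, we obtain
\begin{equation}\label{e:koszul}
\HH^*(H_{S_0},H_S)_{\text{level }q}\ \cong\ \rH^q(S;U_{S_0}),
\end{equation}
where $U_S$ acts by the adjoint action through the projection $U_S\to U_{S_0}$.
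Restriction of cochains corresponds to this projection.
In particular,
\begin{equation}\label{e:top}
\HH^*(H_r,H_r)\text{ vanishes in levels}\geq r.
\end{equation}

\section{Forgetting points}\label{s:forget}

In this section we prove a vanishing theorem for the kernel of $U_S\to U_{S_0}$.
To argue by induction on the number of points, we introduce a family of modules that reproduces itself under cohomology along a fiber.

\subsection{Cohomology along a fiber}\label{ss:fiber}

Our modules are weight graded, bounded below and finite dimensional in each weight.
A module is \emph{built from} a list of modules if it has a filtration, finite in each weight, whose quotients are shifts of members of the list.
Vanishing of $\rH^q(S;-)$ passes from the members of a list to everything built from them.
Filtering $N$ by weight shows that $M\ot N$ is always built from $M$.

For $b\in S$ there is a Hochschild--Serre spectral sequence
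\begin{equation}\label{e:HS}
\rH^i\big(S-b;\,\rH^j(T_b;M)\big)\Longrightarrow \rH^{i+j}(S;M),
\end{equation}
where $\rH^j(T_b;M)=\Ext^j_{T_b}(\kk,M)$ vanishes for $j>1$.
If $T_b$ acts trivially on $M$, then $\rH^0(T_b;M)$ and $\rH^1(T_b;M)$ are built from $M$.

Put
\[
y^b_l=t_{bl}\quad(l\in S-b),\qquad y^b_\infty=-\sum_{l\in S-b}t_{bl}.
\]
Let $s^b_\infty\colon U_{S-b}\to U_S$ be the inclusion.
For $l\in S-b$ let $s^b_l$ be the section of $\pi_b$ given by doubling the point $l$: it sends $t_{ln}$ to $t_{ln}+t_{bn}$ and fixes the generators not involving $l$.
In all cases the image of $s^b_l$ commutes with $y^b_l$.

The group $\rH^1(T_b;M)$ consists of the families $(n_l)_{l\in(S-b)\cup\{\infty\}}$ in $M$ with sum zero, modulo the families $(y^b_ln)_l$.
Restriction to the subalgebra $\kk[y^b_l]$ is the map
\[
\res_l\colon \rH^1(T_b;M)\to M/y^b_lM
\]
taking the $l$-th entry.
By naturality it is a map of graded $U_{S-b}$-modules, the action on the target being through $s^b_l$.

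\subsection{Path modules}

Let $a\in S_1\subseteq S$, and let $\varphi,\psi\colon U_S\to U_{S_1}$ be weight preserving algebra maps with $\pi_a\varphi=\pi_a\psi$.
The subalgebra $T_a\subseteq U_{S_1}$ becomes a $U_S$-module $T_a(\varphi,\psi)$ if an element $t$ of weight one acts by
\[
t\cdot w=\varphi(t)\,w-(-1)^{|t||w|}\,w\,\psi(t).
\]
Fix $a$ and take $S_1=S$.
For $j\in(S-a)\cup\{\infty\}$ put $\rho_j=s^a_j\pi_a$.
We define the \emph{path modules}
\[
R_j=T_a(\id,\rho_j)\big/T_a\,y^a_j\quad(j\neq a),\qquad R_a=T_a^+\subset T_a(\id,\id).
\]
For $j\neq a$ the module $R_j$ is generated by $1$.

Suppose that $|S|\geq3$ and $b\in S-a$.
We write $T'$, $\rho'_j$, $y'_j$, $R'_j$ for the objects $T_a$, $\rho_j$, $y^a_j$, $R_j$ associated with the set $S-b$.
Consider two maps $\alpha,\beta\colon U_S\to U_{S-b}$.
The first is $\pi_b$, and the second is $\pi_a$ followed by renaming $b$ as $a$.
Let
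\[
Q=T'(\alpha,\beta).
\]

\begin{lemma}\label{l:Q}
We have $\rH^0(T_b;Q)=0$, and the maps $\res_l$ induce an isomorphism
\[
\rH^1(T_b;Q)\ \cong\bigoplus_{l\in(S-b)\cup\{\infty\}}R'_l .
\]
\end{lemma}

\begin{proof}
The element $t_{ba}$ acts on $Q$ by zero.
For $l\in S-\{a,b\}$, the element $t_{bl}$ acts by right multiplication by $\pm t_{al}$.
So $Q$ is free of rank one over the free algebra on the latter elements.
There is at least one of them, so $\rH^0=0$.

Suppose that a cocycle has the form $(y^b_ln_l)_l$.
Then $\sum_{l\in S-\{a,b\}}y^b_l(n_l-n_\infty)=0$.
By freeness $n_l=n_\infty$ for these $l$, so the cocycle is the coboundary of $n_\infty$.
Thus $(\res_l)_l$ is injective.
Its image is the kernel of the sum map
\[
\bigoplus\nolimits_l Q/y^b_lQ\longrightarrow Q/T_b^+Q=\kk .
\]

For all $l$ we have $\alpha s^b_l=\id$.
If $l\neq a$, then $\beta s^b_l=\rho'_l$ and $\beta(y^b_l)=y'_l$, so $Q/y^b_lQ=R'_l$.
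If $l=a$, then $\beta s^b_a=\id$ and $\beta(y^b_a)=0$, so $Q/y^b_aQ=\kk\oplus R'_a$.
Projecting away from this summand $\kk$ identifies the kernel with $\bigoplus_lR'_l$.
\end{proof}

\begin{proposition}\label{p:paths}
For every $j\in S\cup\{\infty\}$ we have $\rH^q(S;R_j)=0$ if $q\leq|S|-3$.
\end{proposition}

\begin{proof}
There is nothing to prove if $|S|\leq2$.
Otherwise choose $b\in S$ different from $a$ and $j$.
By \eqref{e:HS} and induction, it suffices to show that $\rH^0(T_b;R_j)=0$ and that $\rH^1(T_b;R_j)$ is built from the modules $R'_l$.

Put $\tau=t_{ab}$, and let $J^n\subseteq T_a$ be spanned by the words with at least $n$ letters $\tau$.
For $t\in U_S$ of weight one and $w\in T'$, the defining relations give
\[
[t,w]\equiv[\alpha t,w]\pmod{J^1},\qquad
[t,\tau]\equiv[\alpha t-\beta t,\tau]\pmod{J^2}.
\]
For $n\geq1$, sending $w_0\tau w_1\cdots\tau w_n$ to $\pm w_0\ot\dots\ot w_n$ therefore identifies the $n$-th graded piece of $T_a(\id,\id)$ with
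\[
Q\ot T'(\beta,\beta)^{\ot(n-1)}\ot T'(\beta,\alpha).
\]
For $T_a(\id,\rho_j)$ the same holds with last factor $T'(\beta,\rho'_j\alpha)$, because $\alpha\rho_j=\rho'_j\alpha$.
Right multiplication by $y^a_j$ induces right multiplication by $y'_j$ on the last factor, and this is injective.
Hence the graded pieces of $R_j$ are obtained by dividing the last factor by $T'y'_j$.

In all cases we get an exact sequence
\[
0\to M\to R_j\to R'_j\to0,
\]
where $T_b$ acts trivially on $R'_j$ and $M$ is built from $Q$.
Moreover, the augmentation of the last factor in the first graded piece gives a surjection $\kappa\colon M\to Q$, with $\kappa(w\tau)=\pm w$ for $w\in T'$, whose kernel is also built from $Q$.

By Lemma~\ref{l:Q}, $\rH^0(T_b;-)$ vanishes on modules built from $Q$, so $\rH^1(T_b;-)$ is exact on them.
Thus $\kappa$ induces a surjection $\rH^1(T_b;M)\to\bigoplus_lR'_l$ whose kernel is built from the $R'_l$.
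We also have an exact sequence
\[
0\to\rH^0(T_b;R_j)\to R'_j\xrightarrow{\,\delta\,}\rH^1(T_b;M)\to\rH^1(T_b;R_j)\to\rH^1(T_b;R'_j)\to0 .
\]

We claim that the $j$-th component of $\kappa\delta$ is an isomorphism $R'_j\to R'_j$.
It sends the class of $w\in T'$ to that of $\kappa(y^b_j\cdot w)$.
If $j=a$, this is $\pm\kappa([\tau,w])=\pm w$.
If $j\neq a$, then
\[
y^b_j\cdot1=y^b_j-\rho_j(y^b_j)=-t_{ba}.
\]
So the generator $1$ is sent to $\pm1$, and the map is surjective, hence bijective, in each weight.

It follows that $\delta$ is injective and that $\operatorname{coker}(\kappa\delta)\cong\bigoplus_{l\neq j}R'_l$.
Therefore $\operatorname{coker}\delta$ is built from the $R'_l$.
So is $\rH^1(T_b;R'_j)$, which completes the induction.
\end{proof}

\begin{theorem}\label{t:vanishing}
If $S_0\subseteq S$ and $I=\ker(U_S\to U_{S_0})$ has the adjoint action, then $\rH^q(S;I)=0$ for $q\leq|S_0|-2$.
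\end{theorem}

\begin{proof}
Suppose first that $S_0=S-a$, so that $I=T_a^+U_{S_0}$.
Let $Z_n\subseteq U_{S_0}$ be spanned by the products of at most $n$ iterated brackets of generators.
It is stable under brackets with generators of $U_{S_0}$, and $[t_{al},Z_n]\subseteq T_a^+Z_{n-1}$.
Hence the subspaces $T_a^+Z_n$ filter $I$ by submodules with quotients $R_a\ot(Z_n/Z_{n-1})$.
So $I$ is built from $R_a$, and Proposition~\ref{p:paths} applies.

In general, $I$ is filtered by the pullbacks of modules $\ker(U_{S_1}\to U_{S_1-a})$ with $|S_1|>|S_0|$.
By \eqref{e:HS}, pulling back along $U_S\to U_{S_1}$ preserves the range of vanishing.
\end{proof}

\subsection{Relative cochains}\label{ss:relative}

Let $G$ be a group of permutations of $S$ fixing $S_0$ pointwise.
The skew group algebra $B_S=H_S\rtimes G$ is graded by $G$ and contains $B_{S_0}=H_{S_0}\ot\kk G$.
We give $\kk G$ weight zero.
All cochains and $A_\infty$-structures on skew group algebras are required to preserve the $G$-grading.
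A Hochschild cochain of $B_S$ is \emph{relative} if it vanishes when all its arguments lie in $B_{S_0}$.

\begin{corollary}\label{c:relative}
Every relative cocycle of level at most $|S_0|-2$ is the coboundary of a relative cochain.
\end{corollary}

\begin{proof}
Fix the drop $e$, and let $S_1$ be $S_0$ or $S$.
Taking the component of $1\in G$ is an equivalence from $G$-graded $B_{S_1}$-bimodules to $G$-equivariant $H_{S_1}$-bimodules.
Consequently
\[
C^*(B_{S_1},B_S)\simeq R\Gamma\big(G;\,C^*(H_{S_1},H_S)\big),
\]
compatibly with restriction.
So the complex of relative cochains is $R\Gamma(G;-)$ of the kernel of $C^*(H_S,H_S)\to C^*(H_{S_0},H_S)$.
By \eqref{e:koszul} and Theorem~\ref{t:vanishing}, this kernel has no cohomology in arities at most $e+|S_0|-2$.
The functor $R\Gamma(G;-)$ preserves that property.
\end{proof}

\section{Non-formality}

Let $\kk$ have characteristic $p$.
Throughout this section $|S_0|=r$ and $S=S_0\sqcup P$, where $|P|=p$ and $G=\Z/p$ permutes $P$ cyclically.

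\subsection{Equivariant minimal models}

The projection $\Conf_S(\R^d)\to\Conf_{S_0}(\R^d)$ is $G$-invariant, so it induces an algebra map $A_{S_0}\ot\kk G\to A_S\rtimes G$.

\begin{lemma}\label{l:model}
If $A_r$ is $A_K$-formal, then $A_S\rtimes G$ has a minimal model in which $m_3,\dots,m_K$ are relative cochains.
\end{lemma}

\begin{proof}
Tensoring with $\kk G$ gives a minimal model on $B_{S_0}$ with $m_3=\dots=m_K=0$.
For any minimal model on $B_S$, the map above induces an $A_\infty$-morphism $f\colon B_{S_0}\to B_S$ whose linear part is the inclusion.
For $n\geq2$ extend $f_n$ to a map $\varphi_n\colon B_S^{\ot n}\to B_S$ preserving the gradings.
Then $f$ is the inclusion followed by $\varphi=(\id,\varphi_2,\dots)$.
After pulling back the structure on $B_S$ along $\varphi$, the inclusion is a strict morphism.
\end{proof}

\subsection{Free actions}\label{ss:free}

\begin{theorem}\label{t:nonformal}
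If $r\geq(d-2)(p-1)+4$, then $A_r$ is not $A_K$-formal.
\end{theorem}

\begin{proof}
Suppose that it is, and take the model of Lemma~\ref{l:model}.
By \eqref{e:level}, the operations $m_3,\dots,m_K$ have level at most $(p-1)(d-2)+2\leq r-2$.
By Corollary~\ref{c:relative}, the first nonzero one can be removed by transport along $\id+\varphi$ with $\varphi$ relative.
This keeps the inclusion of $B_{S_0}$ strict, so we can repeat the step.
We arrive at a minimal model $f\colon B_S\to A_S\rtimes G$ with $m_3=\dots=m_K=0$.

As there are no elements of negative degree, $f$ restricts on $\kk G$ to the strict inclusion.
It therefore gives a quasi-isomorphism of $A_\infty$-bimodules over $\kk G$, and a map of Hochschild complexes
\[
C^*(\kk G,B_S)\longrightarrow C^*(\kk G,A_S\rtimes G)=C^*(G;A_S).
\]
Filter both by arity.
The map is an isomorphism on $E_1$, and the target gives the Borel spectral sequence
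\[
E_2(S)=\rH^*(G;H_S)\Longrightarrow \rH^*_G\big(\Conf_S(\R^d)\big).
\]
In the source, $m_n$ contributes a term of the differential raising arity by $n-1$.
Hence $d_2=\dots=d_{K-1}=0$.
In particular the bottom row of $E_K(S)$ is $\rH^*(G;\kk)$, which is nonzero in every degree.

Now consider the spectral sequence $E(P)$ of $\Conf_P(\R^d)$.
Its top row has index $(p-1)(d-1)=K-2$, so $E_K(P)=E_\infty(P)$.
This page vanishes in total degrees above $pd$, since $G$ acts freely on a manifold of dimension $pd$.
Forgetting $S_0$ gives a map $E(P)\to E(S)$ that is the identity on the bottom row of $E_2$.
It is thus surjective on the bottom row of $E_K$, a contradiction.
\end{proof}

\subsection{Odd dimensions in characteristic two}\label{ss:two}

Let $p=2$ and let $d$ be odd, so that $K=d+1$.
The operations $m_3,\dots,m_{K-1}$ vanish by \eqref{e:level}.
The rule $\partial x_{ij}=1$ defines a $G$-invariant derivation of $H_S$, which we extend to $B_S$ by $\partial(G)=0$.
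It preserves $B_{S_0}$ and $B_P$, and it acts on Hochschild complexes by the Gerstenhaber bracket.

\begin{lemma}\label{l:sphere}
In any minimal model of $A_S\rtimes G$, the cocycle $[\partial,m_K]$ is not a coboundary.
\end{lemma}

\begin{proof}
Let $m^P$ be a minimal model of $A_P\rtimes G$.
The morphism $A_P\rtimes G\to A_S\rtimes G$ shows that $m^P_K$ and the restriction of $m_K$ are cohomologous in $C^*(B_P,B_S)$.
So it suffices to prove that $[\partial,m_K^P]$ is not a coboundary in this complex, for one choice of $m^P$.

Put $n=d-1$, an even number.
We have $B_P=\kk[x,g]/(x^2,g^2-1)$.
Replace $\Conf_P(\R^d)$ by the antipodal $n$-sphere, modeled by the simplicial set whose non-degenerate simplices are the alternating sequences in $\{0,1\}$ of length at most $n+1$.
Let $c_i$ and $\bar c_i$ be dual to the $i$-simplices starting with $0$ and $1$.
Then $gc_i=\bar c_ig$ and $dc_i=c_{i+1}+\bar c_{i+1}$.
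Also $c_ic_j=c_{i+j}$ for $i$ even, and $c_i\bar c_j=c_{i+j}$ for $i$ odd.

Let $z_{i,l}$ be the sum of all words with $i$ letters $g$ and $l$ letters $x$ in the normalized bar construction of $B_P$.
The sum of the contractions of adjacent letters annihilates it.
In Kadeishvili's inductive construction of a strictly unital minimal model $f$, the equations to be solved on these elements are therefore
\begin{align*}
df(z_{i,1})&=[g,f(z_{i-1,1})],\\
df(z_{i,2})&=[g,f(z_{i-1,2})]+\sum_{s=0}^i f(z_{s,1})f(z_{i-s,1})+f_1m^P_{i+2}(z_{i,2}),
\end{align*}
for $0\leq i\leq n$, with $z_{-1,l}=0$.
Any solutions may be chosen.
The first equation is solved by $f(z_{i,1})=c_{n-i}\,g^i$.
Because $n$ is even, the sum in the second is then $(i+1)c_{2n-i}\,g^i$.
This is zero for $i<n$ and equals $c_n$ for $i=n$.
We can thus take $f(z_{i,2})=0$ for $i<n$, and we find $m_K^P(z_{n,2})=x$.
As $m^P_K$ is normalized,
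\[
[\partial,m^P_K](z_{n,2})=1.
\]

On the other hand, a normalized cochain $D\in C^{K-1}(B_P,B_S)$ of drop $2$ satisfies
\[
(\delta D)(z_{n,2})=[g,D(z_{n-1,2})]+[x,D(z_{n,1})]=0,
\]
since $D(z_{n-1,2})\in\kk G$ and $D(z_{n,1})$ has negative weight.
\end{proof}

\begin{theorem}\label{t:two}
If $p=2$ and $d$ is odd, then $A_{r}$ is not $A_K$-formal for $r=d+1$.
\end{theorem}

\begin{proof}
Otherwise Lemma~\ref{l:model} gives a model with $m_K$ relative.
Then $[\partial,m_K]$ is a relative cocycle of level $K-2=r-2$.
It is a coboundary by Corollary~\ref{c:relative}, contradicting Lemma~\ref{l:sphere}.
\end{proof}

\section{Formality}\label{s:formal}

Fix $r\geq2$ and write $A=A_r$ and $H=H_r$.
By \eqref{e:top}, obstructions of level at least $r$ vanish.
We first remove those of level $r-1$ when $d$ is even.
In the next four subsections we work at an odd prime, remove the operations of arity less than $K$, and treat level $r-1$ when $d$ is odd.
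The last subsection assembles the classification.

\subsection{Even dimensions}\label{ss:even}

\begin{proposition}\label{p:even}
Let $d=2\mu$, and let $\kk$ be a field or $\Z$.
Consider a minimal model of $A$ with $m_3=\dots=m_{n-1}=0$.
If $m_n$ has level $r-1$, then it is a coboundary.
\end{proposition}

\begin{proof}
Complex reflections define a based map $Y=\Sigma(\CC P^{\mu-1}_+)\to U(\mu)$ whose composite with $U(\mu)\to S^{d-1}$ has degree $\pm1$ on the top cell.
Since $Y$ is a suspension with free homology, its augmented cochain algebra is formal with trivial products.
It thus has an $A_\infty$-projection to the exterior algebra $\Lambda[\eta]$ on its top class.

The action of $U(\mu)$ on $\Conf_r(\CC^\mu)$ now gives an $A_\infty$-morphism $H\to H\ot\Lambda[\eta]$.
Modulo $\eta$ it is an automorphism with linear part the identity.
After precomposing with the inverse of this automorphism, it has the form $\id+\eta D$ with $D$ an $A_\infty$-derivation.
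The direction maps to $S^{d-1}$ are equivariant, so up to sign $D_1$ is the derivation $\partial$ with $\partial x_{ij}=1$.

In arity $n$ the derivation equation reads $[m_n,D_1]\pm\delta D_{n-1}=0$.
Hence the class $o$ of $m_n$ satisfies $[\partial,o]=0$.
Regarding $x_{12}$ as a Hochschild cocycle of arity zero, we get
\[
[\partial,x_{12}\smile o]=o\pm x_{12}\smile[\partial,o]=o .
\]
But $x_{12}\smile o$ has level $r$, so it is zero by \eqref{e:top}.
\end{proof}

\subsection{Cochains with supports}\label{ss:supports}

Until \S\ref{ss:odd} inclusive, $\kk=\F_p$ with $p$ odd.
For a graph $\Gamma$ on $\{1,\dots,r\}$, let $\rk\Gamma$ be $r$ minus the number of components.
Let $\cO$ be the non-symmetric colored operad whose colors are these graphs, with one operation $(\Gamma_1,\dots,\Gamma_n)\to\Gamma$, $n\geq1$, whenever $\Gamma\subseteq\bigcup\Gamma_i$.
The \emph{excess} of this operation is
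\[
e=\sum\nolimits_i\rk\Gamma_i-\rk\Gamma\ \geq0 .
\]
It is additive under composition.

A differential graded $\cO$-algebra $F$ determines an algebra
\[
\Tot F=\bigoplus\nolimits_\Gamma F(\Gamma)\,\omega_\Gamma ,
\]
where $\omega_\Gamma$ is the exterior product of generators of degree $-1$ indexed by the edges of $\Gamma$.
The product uses $F(\Gamma)\ot F(\Gamma')\to F(\Gamma\cup\Gamma')$.
The differential is that of $F$ plus the alternating sum of the edge deletions.
This is a cochain level version of the atomic complex of \cite{Yuz}.

For a real vector space $V$, let $\Delta_\Gamma\subseteq V^r$ be the subspace where points joined by an edge of $\Gamma$ coincide.
Let $F_V(\Gamma)$ consist of the sections supported on $\Delta_\Gamma$ of the Godement resolution of $\kk$ on $V^r$.
That resolution is a flasque sheaf of algebras, so $F_V$ is an $\cO$-algebra.
The cohomology of $F_V(\Gamma)$ is spanned by a Thom class of degree $\dim V\cdot\rk\Gamma$.
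The Mayer--Vietoris and K\"unneth theorems give multiplicative equivalences
\begin{equation}\label{e:MV}
\Tot F_{\R^d}\simeq A,\qquad F_{V\oplus V'}\simeq F_V\ot F_{V'} .
\end{equation}
The first restricts the summand $\Gamma=\emptyset$ to the configuration space and is zero on the other summands.

Let $\cW$ be the cellular chains of the Boardman--Vogt resolution of $\cO$, or equivalently its bar-cobar resolution \cite{BM1,BM2}.
Its cells are cubes, each lying over an operation of $\cO$, and composition includes a product of cubes as a face.
So the multisimplicial Alexander--Whitney coproduct \cite[\S2.4]{MPS} commutes with composition.
It defines a cup product on the cochains of $\cW$ and a tensor product of $\cW$-algebras.

Suppose that a rank one free module with generator of even degree is given for each color, over an evenly graded commutative ring.
A $\cW$-algebra structure on these modules is a cocycle $\xi$ on $\cW$, with values of the appropriate degrees in the ring, that is \emph{multiplicative}:
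\[
\xi(w\circ_iw')=\xi(w)\,\xi(w'),\qquad \xi(\id)=1 .
\]
Tensor products of such algebras correspond to cup products of cocycles.

\subsection{The Chern cocycle}

We will use the following duality theorem \cite[Theorem~4.4.5]{Lur}.
An augmented $E_2$-algebra over $\kk$ whose augmentation ideal has cohomology of finite type, concentrated in degrees at least $2$, is equivalent to its double $E_2$-Koszul dual by the biduality map.
In particular, Koszul duality is fully faithful on such algebras.

\begin{lemma}\label{l:chern}
There is a multiplicative $\kk$-valued cocycle $\varepsilon=\sum_{i\geq0}\varepsilon_i$ on $\cW$, with $|\varepsilon_i|=2i$, such that:
\begin{enumerate}
\item $\varepsilon_0=1$, and $\varepsilon_i=0$ for $0<i<p-1$;
\item $\varepsilon_i$ vanishes in excess less than $i$;
\item $F_\CC$ is equivalent to the $\cW$-algebra given in excess $e$ by $\varepsilon_e$.
\end{enumerate}
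\end{lemma}

\begin{proof}
Let $C=C^*(BS^1)$, whose cohomology is $\kk[c]$.
Equivariant cochains on $\CC^r$ with supports in the $\Delta_\Gamma$, for the scalar action of $S^1$, form an $\cO$-algebra $\widetilde F$ in $C$-modules with $\widetilde F\ot_C\kk\simeq F_\CC$.
The cohomology of $\widetilde F(\Gamma)$ is free over $\kk[c]$ on a Thom class $\theta_\Gamma$.
Forgetting supports sends $\theta_\Gamma$ to $c^{\rk\Gamma}$, so an operation of excess $e$ acts on Thom classes by $c^e$.

The quotient stacks involved are defined over $\Q$.
By the comparison between singular and \'etale cochains, $\mathrm{Gal}(\overline\Q/\Q)$ acts on the pair $(C,\widetilde F)$; compare \cite{CH}.
Choose $\gamma$ whose $p$-adic cyclotomic character has order $p-1$.
It acts on cohomology in degree $2i$ by $\lambda^i$, for a generator $\lambda$ of $\F_p^\times$.

We next identify $C$ with $\kk[c]$ compatibly with $\gamma$.
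The $E_2$-Koszul dual is the linear dual of the twofold bar construction.
For $\kk[c]$ it is the power series ring $\kk[[z]]$ in degree zero.
For $C$, by the Eilenberg--Moore theorem applied twice, it is the completed group algebra $\kk[[\Z_p(1)]]\cong\kk[[z]]$.
Both $\gamma$ and the scaling $c\mapsto\lambda c$ induce automorphisms of $\kk[[z]]$ of order $p-1$, with the same linear term.
Since this order is prime to $p$, averaging linearizes both, so they are conjugate.
Hence there is an augmented $E_2$-equivalence $C\simeq\kk[c]$ under which $\gamma$ is homotopic to the scaling.

This equivalence induces a monoidal equivalence of derived module categories.
We can therefore rectify $\widetilde F$ to a differential graded $\cO$-algebra over $\kk[c]$ \cite{PS} and transfer its structure to cohomology.
We obtain a $\cW$-algebra on the modules $\kk[c]\theta_\Gamma$, together with a semilinear $\infty$-automorphism $\varphi$ whose linear part $\varphi_0$ multiplies degree $2i$ by $\lambda^i$.
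By degree, the structure cocycle has the form $\sum_{i\leq e}c^{e-i}\varepsilon_i$ in excess $e$, with $\varepsilon_0=1$.
Setting $c=1$ defines $\varepsilon$ and gives (2).
Setting $c=0$ gives (3).

To arrange (1) we argue as in \cite{DH}.
Let $\varphi_i$ be the component of $\varphi$ lowering degree by $2i$.
Conjugate by $\id+\psi$, where $\psi$ is $\kk[c]$-linear and lowers degree by $2i$.
This fixes the lower components and changes $\varphi_i$ by $\pm(\lambda^i-1)\varphi_0\psi$.
So we may assume that $\varphi_i=0$ for $0<i<p-1$.
In this range the structure maps lowering degree by $2i$ then commute with $\varphi_0$.
They vanish because $\lambda^i\neq1$.
\end{proof}

\subsection{Lower obstructions}\label{ss:lower}

Write $d=2\mu+\nu$ with $\nu\in\{0,1\}$.
Give the generator of color $\Gamma$ degree $2\mu\rk\Gamma$ and weight $\rk\Gamma$.
Let $h$ have degree zero and weight one.
Define a $\cW$-algebra $L_h$ over $\kk[h]$ by the cocycle equal to $h^e\varepsilon_e^{\,\mu}$ in excess $e$.
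At $h=1$ it is equivalent to $F_{\CC^\mu}$.
At $h=0$ it is the $\cO$-algebra $L_0$ in which operations of excess zero act by $1$ and all others by $0$.

For a $\cW$-algebra $L$ put
\[
\mathbf A(L)=\Tot\,(F_{\R^\nu}\ot L)^\sharp ,
\]
where $F_{\R^\nu}$ has weight zero and $\sharp$ is the bar-cobar rectification to an $\cO$-algebra.
This construction commutes with base change, and its underlying graded module depends only on that of $L$.
By \eqref{e:MV}, the fiber of $\mathbf A(L_h)$ at $h=1$ is equivalent to $A$.

The complex $\Tot(F_{\R^\nu}\ot L_0)$ splits according to the partition into components of $\Gamma$.
For a partition of rank $w$, the complex of graphs with those components has homology only in the degree of graphs with $w$ edges, since the partition lattice is geometric \cite{Fol,Yuz}.
So the cohomology of $\mathbf A(L_0)$ in weight $w$ is concentrated in degree $dw-w$.

Fix a weight preserving contraction of $\mathbf A(L_0)$ onto its cohomology.
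Suppose that $L$ is a weight graded deformation of $L_0$ with parameters of positive weight.
The perturbation lemma and homotopy transfer give an $A_\infty$-structure on this cohomology tensored with the base ring.
All series are finite in each weight, and the result commutes with base change.

\begin{proposition}\label{p:lower}
The algebra $A$ is $A_{K-1}$-formal.
\end{proposition}

\begin{proof}
Apply the above to $L_h$.
Comparing degrees and weights, a term of $m_n$ containing $h^e$ must satisfy $n-2=e(d-1)$.
Thus $m_1=0$, the product $m_2$ does not involve $h$, and setting $h=1$ gives a minimal model of $A$.
By Lemma~\ref{l:chern}, the structure of $L_h$ does not involve $h$ modulo $h^{p-1}$.
The same then holds for the transferred structure, so the operations with $0<e<p-1$ vanish.
\end{proof}

\subsection{Odd dimensions}\label{ss:odd}

\begin{proposition}\label{p:odd}
Let $d=2\mu+1$ and $r\leq(d-2)(p-1)+3$.
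In the minimal model of Proposition~\ref{p:lower}, the cocycle $m_K$ is a coboundary.
\end{proposition}

\begin{proof}
We lift $m_K$ to a deformation $\widetilde H$ of $H$, describe $\widetilde H$, and show that the class of any such lift reduces to zero.

\emph{The lift.}
Let $\sigma$ be $(-1)^\mu$ times the component of degree $2\mu(p-1)$ of the logarithmic derivative
\[
\varepsilon^{-1}\smile\sum\nolimits_i i\,\varepsilon_i .
\]
Since $\varepsilon$ is multiplicative and composition preserves the coproduct, the cocycle $\sigma$ is additive: it pulls back under each $\circ_i$ to $\sigma\ot1+1\ot\sigma$.
In excess less than $p-1$ we have $\varepsilon=1$, so $\sigma=0$.
In excess $p-1$ we have $\varepsilon=1+\varepsilon_{p-1}$, so $\sigma=\varepsilon_{p-1}^{\,\mu}$.

Let $v$ have degree $d-1$ and weight one.
The cocycle given in excess $e$ by
\[
v^e+h^{p-1}v^{e-p+1}\sigma
\]
is therefore defined and multiplicative over $\kk[v,h]/(h^p)$.
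Call the resulting $\cW$-algebra $L$.
Modulo $v$ it is $L_h/(h^p)$, and modulo $h^{p-1}$ it does not involve $h$.

Transfer the structure of $\mathbf A(L)$ as in \S\ref{ss:lower}.
Again a term of $m_n$ containing $h^e$ has $n-2=e(d-1)$.
So $m_2$ defines an algebra $\widetilde H$, free over $\kk[v]$, with $\widetilde H/(v)=H$.
The only other operation is $h^{p-1}\widetilde m_K$, where $\widetilde m_K$ is a $\kk[v]$-linear Hochschild cocycle of $\widetilde H$ reducing to $m_K$.

\emph{The deformed algebra.}
At $h=0$ the algebra $\mathbf A(L)$ is equivalent, up to regrading, to the Rees algebra of $\Tot F_\R$ filtered by $\rk\Gamma$.
The cohomology of $\Tot F_\R$ is the algebra of functions on the $r!$ components of $\Conf_r(\R)$.
Hence $\widetilde H$ is a subalgebra of the polynomials in $v$ with such functions as coefficients.
It is generated in weight one, because $H$ is.
Its weight one part comes from graphs with at most one edge, so it is spanned by $v$ and the elements
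\[
s_{ij}=v\cdot\operatorname{sign}(a_i-a_j),\qquad (a_1,\dots,a_r)\in\Conf_r(\R).
\]
This is the Rees algebra of the Varchenko--Gelfand filtration \cite{VG}.

Let $E$ be the subalgebra generated by the $s_{ij}$.
It contains $u=v^2$.
Reversal of the line acts on the weight $w$ part of $E$ by $(-1)^w$.
Since $p$ is odd, it follows that
\[
\widetilde H=E\oplus vE=E\ot_{\kk[u]}\kk[v],\qquad E/(u)=H .
\]
The Poincar\'e polynomial of $H$ has degree $r-1$ and vanishes at $-1$.
So in each weight $w\geq r-2$ the algebra $E$ has dimension $r!/2$ and contains all functions of parity $(-1)^w$.
Putting $\Phi=E[u^{-1}]$, we conclude that
\begin{equation}\label{e:quotient}
\Phi/E\text{ vanishes in weights}\geq r-2,
\end{equation}
and that $\Phi$ is a product of $r!/2$ copies of $\kk[u^{\pm1/2}]$.

\emph{Vanishing.}
The algebra $\Phi$ is separable over $\kk[u^{\pm1}]$, so $\HH^K_{\kk[u]}(E,\Phi)=0$.
Hence the connecting map
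\[
\HH^{K-1}_{\kk[u]}(E,\Phi/E)\longrightarrow\HH^K_{\kk[u]}(E,E)
\]
is surjective.
As $E$ is free over $\kk[u]$ and $E/(u)$ is Koszul, the $n$-th term of the minimal bimodule resolution of $E$ over $\kk[u]$ is generated in weight $n$.
A class of drop $p-1$ in the source is thus represented by a map sending the generators to weight
\[
K-p=(d-2)(p-1)+1\geq r-2 .
\]
It vanishes by \eqref{e:quotient}, so $\HH^K_{\kk[u]}(E,E)$ is zero in drop $p-1$.

The class of $\widetilde m_K$ lies in $\HH^K_{\kk[v]}(\widetilde H,\widetilde H)=\HH^K_{\kk[u]}(E,E\oplus vE)$.
Its first component is zero by what we just proved, and its second component reduces to zero modulo $v$.
\end{proof}

\subsection{Classification}

Recall the thresholds $r_p(d)$ from the introduction, and that $K=(p-1)(d-1)+2$.

\begin{theorem}\label{t:main}
Let $d\geq2$ and $r\geq1$.
\begin{enumerate}
\item Over a field of characteristic $p$, the cochain algebra of $\Conf_r(\R^d)$ is formal if and only if $r\leq r_p(d)$.
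For $r>r_p(d)$ it is $A_{K-1}$-formal but not $A_K$-formal.
\item Over $\Z$, it is formal if and only if $r\leq2\lfloor d/2\rfloor+1$.
\end{enumerate}
The same holds for the algebras dual to $\mathcal X_d(r)$ and $\mathcal E_d(r)$.
\end{theorem}

\begin{proof}
The case $r=1$ is trivial.
For $r>r_p(d)$, the failure of $A_K$-formality is given by Theorems~\ref{t:nonformal} and~\ref{t:two}.
Reduction modulo $2$ then gives non-formality over $\Z$ for $r>r_2(d)$.
The $A_{K-1}$-formality follows from \eqref{e:level} if $p=2$, and from Proposition~\ref{p:lower} if $p$ is odd.

Let $\kk=\Z$ and $r\leq r_2(d)$.
Every higher operation has level at least $d$.
This is at least $r$ if $d$ is odd, and at least $r-1$ if $d$ is even.
So \eqref{e:top} and Proposition~\ref{p:even} remove these operations one after another.

Let $\kk=\F_p$ with $p$ odd and $r\leq r_p(d)$, and start from the model of Proposition~\ref{p:lower}.
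The remaining higher operations have level at least $(d-2)(p-1)+2\geq r-1$.
If $d$ is even, they are removed as before.
If $d$ is odd, Proposition~\ref{p:odd} removes $m_K$.
The later operations then have level at least $r$, since $d\geq3$, and are removed by \eqref{e:top}.

The positive statements pass to all fields of the given characteristic by extension of scalars.
The last assertion follows from the zig-zags of coalgebras in \cite[\S\S4.2--4.3]{MPS}.
\end{proof}

For example, the largest number of points with formal cochains is as follows.
\[
\begin{array}{c|ccccc}
d & 2&3&4&5&6\\ \hline
\Z,\ \F_2 & 3&3&5&5&7\\
\F_3 & 3&5&7&9&11\\
\F_5 & 3&7&11&15&19
\end{array}
\]
In particular, $\Conf_4(\R^3)$ is non-formal only in characteristic $2$, whereas the pure braid groups on four or more strands are non-formal in every positive characteristic.

\begin{thebibliography}{MPS}

\bibitem[BH]{BH} P. Boavida de Brito and G. Horel, \emph{On the formality of the little disks operad in positive characteristic}, J. Lond. Math. Soc. 104 (2021). arXiv:1903.09191.

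\bibitem[BM1]{BM1} C. Berger and I. Moerdijk, \emph{The Boardman--Vogt resolution of operads in monoidal model categories}, Topology 45 (2006).

\bibitem[BM2]{BM2} C. Berger and I. Moerdijk, \emph{Resolution of coloured operads and rectification of homotopy algebras}, Contemp. Math. 431 (2007).

\bibitem[CG]{CG} F. R. Cohen and S. Gitler, \emph{On loop spaces of configuration spaces}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem[CH]{CH} J. Cirici and G. Horel, \emph{\'Etale cohomology, purity and formality with torsion coefficients}, J. Topol. 15 (2022). arXiv:1806.03006.

\bibitem[DH]{DH} G. C. Drummond-Cole and G. Horel, \emph{Homotopy transfer and formality}, Ann. Inst. Fourier 71 (2021). arXiv:1906.03475.

\bibitem[Fol]{Fol} J. Folkman, \emph{The homology groups of a lattice}, J. Math. Mech. 15 (1966).

\bibitem[Iha]{Iha} Y. Ihara, \emph{On the stable derivation algebra associated with some braid groups}, Israel J. Math. 80 (1992).

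\bibitem[Kad]{Kad} T. V. Kadeishvili, \emph{On the homology theory of fibre spaces}, Russian Math. Surveys 35 (1980).

\bibitem[Kon]{Kon} M. Kontsevich, \emph{Operads and motives in deformation quantization}, Lett. Math. Phys. 48 (1999).

\bibitem[Lef]{Lef} K. Lef\`evre-Hasegawa, \emph{Sur les $A_\infty$-cat\'egories}, thesis, Universit\'e Paris 7 (2003).

\bibitem[Lur]{Lur} J. Lurie, \emph{Derived algebraic geometry X: formal moduli problems} (2011).

\bibitem[LV]{LV} P. Lambrechts and I. Voli\'c, \emph{Formality of the little $N$-disks operad}, Mem. Amer. Math. Soc. 230 (2014).

\bibitem[MPS]{MPS} A. M. Medina-Mardones, A. Pizzi and P. Salvatore, \emph{Multisimplicial chains and configuration spaces}. arXiv:2012.02060.

\bibitem[PS]{PS} D. Pavlov and J. Scholbach, \emph{Admissibility and rectification of colored symmetric operads}, J. Topol. 11 (2018).

\bibitem[Sal]{Sal} P. Salvatore, \emph{Non-formality of planar configuration spaces in characteristic 2}, Int. Math. Res. Not. (2020), no.~10. arXiv:1701.06816.

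\bibitem[VG]{VG} A. N. Varchenko and I. M. Gelfand, \emph{Heaviside functions of a configuration of hyperplanes}, Funct. Anal. Appl. 21 (1987).

\bibitem[Yuz]{Yuz} S. Yuzvinsky, \emph{Small rational model of subspace complement}, Trans. Amer. Math. Soc. 354 (2002).

\end{thebibliography}

\end{document}
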